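\documentclass[a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\bkt}{\beta_{\mathrm{KT}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{On the Kosterlitz--Thouless Phase of the Long-Range Plane Rotator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the two-dimensional XY model with couplings $|x|^{-2-\sigma}$ has a
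Berezinskii--Kosterlitz--Thouless phase for all $\sigma<2$ close enough to $2$, although the
couplings then have infinite second moment and the model orders at low temperature.
This phase extends to inverse temperatures of order $\log\frac1{2-\sigma}$, and for $\sigma=2$
correlations decay algebraically at every temperature.
The proof bounds the two point function by a ratio of partition functions, and this ratio by two
point functions at shorter distances.
We also show that a weak long-range perturbation of the nearest neighbour model preserves algebraic
decay if $2-\sigma<\min\{\frac14,\frac1{2\pi\Upsilon}\}$, where $\Upsilon$ is the helicity modulus,
and that it creates long range order if $2-\sigma$ exceeds the unperturbed decay exponent.
\end{abstract}

\maketitle

\section{Introduction}

In two dimensions, long spin waves cost so little energy that a continuous symmetry cannot be broken
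at positive temperature, as long as the couplings have a finite second moment \cite{MW}.
The plane rotator, or XY model, has a phase transition nonetheless. At low temperature the nearest
neighbour model is in the Berezinskii--Kosterlitz--Thouless (BKT) phase, where the two point function
is bounded from above \cite{MS} and from below \cite{FS,vEL} by powers of the distance.

For couplings $|x|^{-2-\sigma}$, the second moment diverges exactly when $\sigma\le2$.
If $\sigma>2$, correlations decay at least algebraically at all temperatures \cite{MMR,GV}.
If $\sigma=2$, the symmetry is still unbroken \cite{Pfister,ISV}, but the known upper bound is only
logarithmic \cite{MMR}. If $\sigma<2$, there is long range order at low temperature \cite{KP,FILS}.
To our knowledge, no result excludes long range order for $\sigma<2$ at any temperature where the
susceptibility is infinite.

Whether a BKT phase survives for $\sigma<2$ is disputed. According to Sak \cite{Sak}, a short-range
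critical theory with anomalous dimension $\eta$ is stable against the long-range tail as long as
$\sigma>2-\eta$. Applying this along the BKT line, Giachetti, Defenu, Ruffo and Trombettoni
\cite{GDRT} predicted three phases for $\frac74<\sigma<2$, with a BKT phase between the disordered and
the ordered one. Large Monte Carlo simulations \cite{XYZFD,YXZDF} led to the opposite conclusion: a
single transition from disorder to order for every $\sigma<2$, and logarithmic behaviour at
$\sigma=2$. They form part of a broader case for replacing Sak's boundary by $\sigma=2$ \cite{XFD}.
A third analysis \cite{WWK} argues that the BKT transition persists for all $\sigma$.

\smallskip
In this article, we show that the intermediate phase exists. Theorem~\ref{thm:main} establishes it for
the pure power law and all $\sigma<2$ close to $2$, and determines the order of the temperature at
which it ends. Theorems~\ref{thm:stable} and~\ref{thm:order} treat weak long-range perturbations of
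the nearest neighbour model on either side of Sak's boundary.

One step of our argument resembles an idea in the work of Betz, Hinrichs, Kraft and Polzer on the spin boson model
\cite{BHKP}. They write the quantity that detects an infrared catastrophe as a ratio of two partition
functions with different pair interactions. Jensen's inequality then bounds the logarithm of this
ratio by a moment of the interaction \emph{weighted with spin correlations}. In their setting, long
range order makes the weighted moment diverge along with the bare one. Here a similar estimate works in the other
direction. The complex translation of McBryan and Spencer \cite{MS} produces a ratio of partition
functions, which is usually estimated by the bare second moment of the couplings. We estimate it by the
weighted moment, which can be finite when the bare one is not. A related principle, that a long
bond matters only if both of its ends are well connected, underlies the work of Aizenman and Newman on
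$1/|x-y|^2$ percolation \cite{AN}.

The difficulty is that the correlations in this estimate belong to a model with increased
couplings. Bounding them in the same way increases the couplings again, and so on through all scales.
The main new ingredient is a class of inhomogeneous couplings that is preserved by this procedure.
It turns the estimate into a closed induction.

\smallskip
Several questions remain open. For the pure power law, our range of $\sigma$ is not explicit, and we do
not reach the predicted value $\frac74$. For weak perturbations, our two criteria are complementary only
if one accepts the expected relations between helicity modulus and decay exponent in the nearest
neighbour model; see Remark~\ref{rem:sak}. We also say nothing about the nature of the transition from
the BKT phase to the ordered phase.

\subsection*{Structure of the Article}
Section~\ref{sec:results} introduces the models and states the results.
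The induction is set up in Section~\ref{sec:ratio}, whose central estimate is
Proposition~\ref{prop:key}. Section~\ref{sec:stable} combines it with a deformation that depends on the
configuration, which brings in the helicity modulus. The statements on long range order are derived
from the infrared bound in Section~\ref{sec:order}. Appendix~\ref{app} contains a lattice sum.

\section{Phases of the Long-Range Plane Rotator}\label{sec:results}

We first fix the terminology, then recall what we need about the nearest neighbour model, and finally
state our theorems.

\subsection{Gibbs States}
A configuration is a point $\theta\in\T^{\Z^2}$, where $\T=\R/2\pi\Z$. We write $|\cdot|$ for the
Euclidean norm, $u\sim v$ if $|u-v|=1$, and $\nabla_{uv}f=f_u-f_v$. \emph{Couplings} are real numbers
$J_{uv}=J_{vu}$, $u\ne v$, with $\sup_u\sum_v|J_{uv}|<\infty$. They include the inverse temperature.
A probability measure $\mu$ is a \emph{Gibbs state} for $J$ if, for each finite $\Lambda$, the
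conditional density of $\theta_\Lambda$ given the other spins is proportional to
\[
\exp\Big(\sum_{\{u,v\}\cap\Lambda\ne\emptyset}J_{uv}\cos\nabla_{uv}\theta\Big).
\]
We denote expectations by $\mu[\,\cdot\,]$ and put $G_\mu(x,y)=\mu[\e^{\ii(\theta_x-\theta_y)}]$.
The two families of main interest are
\begin{align}
J_{uv}&=\beta|u-v|^{-2-\sigma},\label{eq:pure}\\
J_{uv}&=\beta\mathbf 1_{u\sim v}+\eps|u-v|^{-2-\sigma}.\label{eq:pert}
\end{align}
For nonnegative couplings, the finite volume two point function is increasing in each $J_{uv}$, by
Ginibre's inequality \cite{Ginibre}. In particular it has an infinite volume limit with free boundary
conditions, which we call $G^{\mathrm f}(x-y)$. We say that the model \eqref{eq:pure} or
\eqref{eq:pert} is
\begin{itemize}
\item \emph{disordered}, if $\sum_xG^{\mathrm f}(x)<\infty$;
\item \emph{in the BKT phase}, if there are $c,C,\eta>0$ such that $G^{\mathrm f}(x)\ge c|x|^{-1}$ for
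$x\ne0$, and $|G_\mu(x,y)|\le C|x-y|^{-\eta}$ for every Gibbs state $\mu$ and all $x\ne y$;
\item \emph{ordered}, if $\liminf_{|x|\to\infty}|G_\mu(0,x)|>0$ for some Gibbs state $\mu$.
\end{itemize}
It is classical that the model is disordered when $\sum_vJ_{0v}$ is small \cite{AS}.

\subsection{The Nearest Neighbour Model}
Let $G^0_\beta$ be the function $G^{\mathrm f}$ for $J_{uv}=\beta\mathbf 1_{u\sim v}$. We use two known
facts about this model.
\begin{enumerate}
\item[(N1)] There is $\bkt\in(0,\infty)$ such that $G^0_\beta$ decays exponentially for $\beta<\bkt$, while
$G^0_\beta(x)\ge c|x|^{-1}$ for $\beta\ge\bkt$ and $x\neq0$ \cite[Thm.~1]{vEL}.
\item[(N2)] For every $\beta$ there is exactly one translation invariant Gibbs state $\nu$, and it is
extremal among all Gibbs states \cite{BFL}.
\end{enumerate}

The helicity modulus \cite{FBJ} is the response of the free energy to a twist of the boundary spins.
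We use the following version. For $\ell\ge2$, consider the block $B=\{0,\dots,\ell\}^2$ with interior
$B^\circ=\{1,\dots,\ell-1\}^2$. Let $E_B$ consist of the $2\ell^2$ edges that point upwards or to the
right from a site of $\{0,\dots,\ell-1\}^2$, and let $H_B=-\beta\sum_{e\in E_B}\cos\nabla_e\theta$.
Write $\langle\cdot\rangle_B$ and $\Var_B$ for mean and variance over $\theta_{B^\circ}$ with weight
$\e^{-H_B}$. For $p\in\R^2$ put $\lambda_p(u)=p\cdot u$ and
\begin{equation}\label{eq:Phi}
\begin{aligned}
\Phi_B(p)&=-\partial_s^2\Big|_{s=0}\log\int\e^{-H_B(\theta+s\lambda_p)}\dd\theta_{B^\circ}\\
&=\beta\sum_{e\in E_B}(\nabla_e\lambda_p)^2\langle\cos\nabla_e\theta\rangle_B
-\beta^2\Var_B\Big(\sum_{e\in E_B}\nabla_e\lambda_p\,\sin\nabla_e\theta\Big).
\end{aligned}
\end{equation}
This is a function of the boundary spins. By (N2), $\nu$ is invariant under the symmetries of $\Z^2$.
Treating the $2\ell$ edges of $E_B$ that do not touch $B^\circ$ separately, one sees that the quadratic
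form $p\mapsto\nu[\Phi_B(p)]$ is invariant under rotation by $\pi/2$. We may therefore define
\begin{equation}\label{eq:Ups}
\nu[\Phi_B(p)]=\Upsilon_\ell\,\ell^2|p|^2,\qquad\Upsilon(\beta)=\inf_{\ell\ge2}\Upsilon_\ell .
\end{equation}
It is clear from \eqref{eq:Phi} that $\Upsilon(\beta)\le\beta$.

\subsection{Existence of the Intermediate Phase}
Our main result concerns the pure power law. Together with the disordered regime at small $\beta$, it
shows that this model has three phases when $\sigma$ is slightly below $2$.

\begin{thm}\label{thm:main}
There are $\sigma_0<2$ and $0<c<C<\infty$, with $c\log\frac1{2-\sigma_0}>\bkt$, such that for
$\sigma_0<\sigma<2$ the model \eqref{eq:pure} is
\begin{enumerate}
\item[(i)] in the BKT phase if $\bkt\le\beta\le c\log\frac1{2-\sigma}$;
\item[(ii)] ordered if $\beta\ge C\log\frac1{2-\sigma}$.
\end{enumerate}
For $\sigma=2$, it is in the BKT phase for all $\beta\ge\bkt$.
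\end{thm}

The new part is the upper bound on correlations. It needs neither ferromagnetism nor translation
invariance.

\begin{thm}\label{thm:decay}
There is a universal constant $C_*$ with the following property. Let $A>0$ and
$\eta=\e^{-C_*(1+A)}$. If $|J_{uv}|\le A|u-v|^{-4+\eta/2}$ for all $u\ne v$, then every Gibbs state
satisfies
\[
|G_\mu(x,y)|\le4|x-y|^{-\eta}\qquad\text{for all }x\ne y.
\]
\end{thm}

\begin{rem}
At low temperature the exponent $\eta$ is tiny. The logarithmic behaviour at $\sigma=2$ reported in
\cite{XYZFD} may thus persist over very many scales, but it cannot be the asymptotic one.
\end{rem}

Next, we ask for which $\sigma$ a weak long-range tail destroys the BKT phase of the nearest neighbour
model.

\begin{thm}\label{thm:stable}
Let $\beta>0$ and $0\le2-\sigma<\eta\le\frac14$, and assume that $2\pi\Upsilon(\beta)\eta<1$. Then there
are $A,C>0$ such that, whenever $|J_{uv}-\beta\mathbf 1_{u\sim v}|\le A|u-v|^{-2-\sigma}$ for all
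$u\neq v$, every Gibbs state satisfies
\[
|G_\mu(x,y)|\le C|x-y|^{-\eta}\qquad\text{for all }x\ne y.
\]
\end{thm}

The converse is a short consequence of the infrared bound.

\begin{thm}\label{thm:order}
Let $0<\sigma<2$. If $G^0_\beta(x)\ge c|x|^{-\eta}$ for some $c>0$, some $0<\eta<2-\sigma$ and all
$x\neq0$, then the model \eqref{eq:pert} is ordered for every $\eps>0$.
\end{thm}

\begin{rem}\label{rem:sak}
The hypothesis of Theorem~\ref{thm:stable} allows small changes of $\beta$. Since
$\Upsilon(\beta)\le\beta$, it follows from (N1) and Ginibre's inequality that \eqref{eq:pert} is in the
BKT phase on an interval of $\beta$ whenever $2-\sigma<\min\{\frac14,\frac1{2\pi\bkt}\}$ and $\eps$ is
small. With the numerical value $\bkt\approx1.12$ \cite{Has}, this covers $\sigma>1.86$.

It is expected that $G^0_\beta$ decays with exponent $\eta(\beta)=\frac1{2\pi\Upsilon(\beta)}$ for
$\beta\ge\bkt$, and that $\eta(\bkt)=\frac14$ \cite{NK}. Under these two assumptions, which concern only
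the nearest neighbour model, Theorems~\ref{thm:stable} and~\ref{thm:order} give exactly Sak's boundary
$\sigma=2-\eta(\beta)$, and hence the value $\frac74$ of \cite{GDRT}. A proof of the second assumption
has been announced in \cite{OAI}. We do not prove the first one, and none of our theorems uses either.
\end{rem}

\section{Correlations and Ratios of Partition Functions}\label{sec:ratio}

In this section, $C$ denotes universal constants. We begin with the bound of McBryan and Spencer. In
view of Section~\ref{sec:stable}, we allow the translation to depend on the configuration.

\begin{lem}\label{lem:MS}
Let $\mu$ be a Gibbs state for $J$. Let $(\xi_u)_{u\in\Z^2}$ be smooth real functions of finitely many
spins, all but finitely many of them zero, and assume that $\xi_x$ and $\xi_y$ are constant. With
$D\xi=(\partial\xi_u/\partial\theta_v)_{u,v}$, we have
\[
|G_\mu(x,y)|\le\e^{-(\xi_x-\xi_y)}\,\mu\Big[|\det(1+\ii D\xi)|\,
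\exp\Big(\sum_{\{u,v\}}J_{uv}(\cosh\nabla_{uv}\xi-1)\cos\nabla_{uv}\theta\Big)\Big].
\]
\end{lem}

\begin{proof}
Choose a finite set $\Lambda$ containing $x$, $y$, the sites where $\xi_u\not\equiv0$, and the sites on
which $\xi$ depends. Condition on the spins outside $\Lambda$. The product $F$ of
$\e^{\ii(\theta_x-\theta_y)}$ and the conditional Boltzmann weight extends holomorphically to
$(\mathbb C/2\pi\Z)^\Lambda$. The form $F(z)\bigwedge_u\mathrm dz_u$ is closed, so Stokes' theorem for the
homotopy $\theta\mapsto\theta+\ii s\xi(\theta)$, $0\le s\le1$, yields
\[
\int F(\theta)\dd\theta_\Lambda=\int F(\theta+\ii\xi(\theta))\det(1+\ii D\xi)\dd\theta_\Lambda .
\]
Now take absolute values, use $\operatorname{Re}\cos(s+\ii s')=\cos s\cosh s'$, normalize, and average
over the spins outside $\Lambda$.
\end{proof}

For constant $\xi$, the expectation on the right is the ratio of the partition functions with couplings
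$J\cosh\nabla\xi$ and $J$. As in \cite{BHKP}, we estimate such ratios by Jensen's inequality. If $U$ is
bounded and $\mu'=\e^{2U}\mu/\mu[\e^{2U}]$, then $1/\mu[\e^{2U}]=\mu'[\e^{-2U}]\ge\e^{-2\mu'[U]}$, i.e.,
\begin{equation}\label{eq:Jensen}
\tfrac12\log\mu[\e^{2U}]\le\mu'[U].
\end{equation}
The factor $2$ is included for later use of the Cauchy--Schwarz inequality. Since the right side refers
to $\mu'$, we need a class of couplings that contains those of $\mu'$.

Fix $\beta\ge0$, $A>0$ and $\delta\in[0,\frac14]$. For a finite set $X\subset\Z^2$, which will record the
centres of the earlier translations, put $d_X(u)=\max\{1,\dist(u,X)\}$, with $d_\emptyset=\infty$, and
\[
\omega_X(u,v)=\Big(1+\frac{|u-v|}{d_X(u)}\Big)^{1/2}\Big(1+\frac{|u-v|}{d_X(v)}\Big)^{1/2}.
\]
Let $\mathcal C(X)$ be the set of real symmetric $I$ with
\[
|I_{uv}|\le A|u-v|^{-4+\delta}\omega_X(u,v)\qquad\text{for all }u\ne v.
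\]
As $\omega_X(u,v)\le1+|u-v|$, every $I\in\mathcal C(X)$ satisfies
\begin{equation}\label{eq:summable}
\sup_u\sum_v|I_{uv}|\le CA .
\end{equation}
A set is \emph{$s$-separated} if distinct points of it have distance at least $s$. For $r\ge1$, we call
$(X,x,y,I,\mu)$ \emph{admissible at scale $r$} if
\begin{itemize}
\item $x,y\notin X$ are distinct, and $X'=X\cup\{x,y\}$ is $3r$-separated;
\item $I\in\mathcal C(X)$, and $\mu$ is a Gibbs state for $\beta\mathbf 1_{u\sim v}+I_{uv}$.
\end{itemize}
The quantity for which we run the induction is
\[
g(r)=\sup\big\{|G_\mu(x,y)|:\ (X,x,y,I,\mu)\text{ admissible at scale }r\big\},\qquad r\ge1 .
\]
For $0<r<1$, we set $g(r)=1$.

To define the translation, let $\gamma:[0,\infty)\to(0,\frac14]$ be nonincreasing, and put
$\Gamma(s)=\int_0^s\gamma$ and $\langle u\rangle=\max\{1,|u|\}$. Given an admissible tuple at scale $r$,
let
\begin{equation}\label{eq:a}
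b(u)=\big(\Gamma(\log r)-\Gamma(\log\langle u\rangle)\big)_+,\qquad a_u=b(u-x)-b(u-y).
\end{equation}
Then $a$ is supported in the two disjoint open discs of radius $r$ around $x$ and $y$, and
$a_x-a_y=2\Gamma(\log r)$. Call an ordered pair $(u,v)$ of distinct sites \emph{relevant} if $a_u\ne0$
and $|a_v|\le|a_u|$. Every pair on which $a$ does not vanish identically has a relevant ordering. For a
relevant pair we always write
\[
t=d_{X'}(u),\qquad\rho=|u-v| .
\]
Note that $t$ equals $\langle u-x\rangle$ or $\langle u-y\rangle$, and that $t<r$.

\begin{lem}\label{lem:closure}
For an admissible tuple, the following holds.
\begin{enumerate}
\item[(i)] $\omega_X(u,v)\,\e^{|\nabla_{uv}a|}\le\omega_{X'}(u,v)$ for all $u\ne v$.
\item[(ii)] $|\nabla_{uv}a|\le2\gamma(\log t)\log(1+\rho/t)$ for every relevant pair.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We add the points $x$ and $y$ one after the other. It then suffices to prove
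\[
\omega_X(u,v)\,\e^{|b(u-x)-b(v-x)|}\le\omega_{X\cup\{x\}}(u,v)\qquad\text{if }\dist(x,X)\ge3r .
\]
We may assume that $t:=\langle u-x\rangle\le\langle v-x\rangle$ and $t<r$. Then $d_X(u)\ge2r$ and
$d_{X\cup\{x\}}(u)=t$. Put $z=|u-v|/t$, $s=r/t$ and $m=\min\{1+z,s\}\ge1$. Since $\gamma\le\frac14$, we
have $\e^{|b(u-x)-b(v-x)|}\le m^{1/4}$. The factor of $\omega$ belonging to $v$ does not decrease when $x$
is added. The square of the factor belonging to $u$ is multiplied by at least
\[
\frac{1+z}{1+z/(2s)}\ \ge\ \frac{m}{1+(m-1)/(2m)}=\frac{2m^2}{3m-1}\ \ge\ m^{1/2}.
\]
The first inequality holds because its left side is increasing in $z$ and in $s$. The second one is
$2m^{3/2}\ge3m-1$, which follows from convexity.

(ii) By symmetry, let $a_u>0$. If $a_v\ge0$, then
\[
0\le\nabla_{uv}a\le\Gamma(\log(t+\rho))-\Gamma(\log t)\le\gamma(\log t)\log(1+\rho/t).
\]
If $a_v<0$, then $\rho\ge r$, and $|\nabla_{uv}a|\le2a_u\le2\gamma(\log t)\log(r/t)$.
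\end{proof}

We can now bound the contribution of the couplings $I$ to the ratio of partition functions. It is
governed by
\begin{equation}\label{eq:U}
U=\sum_{\{u,v\}}I_{uv}(\cosh\nabla_{uv}a-1)\cos\nabla_{uv}\theta .
\end{equation}
For $M\ge1$, define
\[
h(s)=M\e^{-\Gamma(\log_+s)},\qquad
\Theta=M\sup_{s\ge0}\ \gamma(s)\Big(1+\int_0^s\e^{\delta s'-\Gamma(s')}\dd s'\Big).
\]
The integral in $\Theta$ plays the role of the second moment of the couplings up to distance $\e^s$,
weighted with the correlation bound $h$.

\begin{prop}\label{prop:key}
There is a universal constant $C_0$ with the following property. If $r\ge1$ and $g\le h$ on $(0,r/3]$,
then every admissible tuple at scale $r$ satisfies
\[
\tfrac12\log\mu[\e^{2U}]\le C_0A\Theta\big(1+\Gamma(\log r)\big).
\]
\end{prop}

\begin{proof}
The measure $\mu'=\e^{2U}\mu/\mu[\e^{2U}]$ is a Gibbs state for $\beta\mathbf 1_{u\sim v}+I'_{uv}$, where
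$I'_{uv}=I_{uv}(2\cosh\nabla_{uv}a-1)$. Since $2\cosh s-1\le\e^{|s|}$, Lemma~\ref{lem:closure}(i) shows
that $I'\in\mathcal C(X')$.

For a relevant pair, let $m=\min\{\rho,t,d_{X'}(v)\}$, so that $m<r$. If $m\ge3$, then $(X',u,v,I',\mu')$ is
admissible at scale $m/3$. Otherwise $g(m/3)=1$. In both cases
\[
|\mu'[\cos\nabla_{uv}\theta]|\le g(m/3)\le h(m/3).
\]
We insert this into \eqref{eq:Jensen}, and use $\cosh s-1\le\frac12s^2\e^{|s|}$ and both parts of
Lemma~\ref{lem:closure}. This gives
\begin{equation}\label{eq:sum}
\tfrac12\log\mu[\e^{2U}]\le2A\sum_{(u,v)\text{ relevant}}
\gamma(\log t)^2\,\rho^{-4+\delta}\,\omega_{X'}(u,v)\log^2(1+\rho/t)\,h(m/3).
\end{equation}
Fix $u$, and abbreviate $S=M\big(1+\int_0^{\log t}\e^{\delta s-\Gamma(s)}\dd s\big)$. We will use that
$h(s')\le h(s)\le(s'/s)^{1/4}h(s')$ for $0<s\le s'$.

If $\rho\le t/2$, then $d_{X'}(v)\ge t/2\ge\rho$. Hence $m=\rho$ and $\omega_{X'}(u,v)\le2$. Summing over
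dyadic shells, we find that these $v$ contribute at most
\[
C\gamma(\log t)^2\,t^{-2}\sum_{1\le|z|\le t/2}|z|^{-2+\delta}h(|z|)\le C\gamma(\log t)^2\,t^{-2}S
\]
to the sum in \eqref{eq:sum}.

If $\rho>t/2$, then $h(m/3)\le C(1+t/d_{X'}(v))^{1/2}h(t)$. The set $X'$ is $t$-separated, so by
Lemma~\ref{lem:sum} these $v$ contribute at most $C\gamma(\log t)^2t^{-2+\delta}h(t)$. Moreover
$t^\delta h(t)\le S$, because the derivative of $\e^{\delta s-\Gamma(s)}$ is at most
$\e^{\delta s-\Gamma(s)}$.

Since $\gamma(\log t)S\le\Theta$, the sum over all $v$ is at most $C\Theta\gamma(\log t)t^{-2}$. Finally,
as $\gamma$ is nonincreasing,
\[
\sum_{u:\,a_u\ne0}\gamma(\log t)\,t^{-2}\le C\sum_{j\ge0:\,2^j<r}\gamma(j\log2)
\le C\big(1+\Gamma(\log r)\big).\qedhere
\]
\end{proof}

To obtain algebraic decay, it remains to find a profile $\gamma$ that is bounded away from zero and makes
$A\Theta$ small. A constant profile would only work for small $A$.

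\begin{proof}[\textbf{Proof of Theorem~\ref{thm:decay}}]
We take $\beta=0$ and $M=\e$. Let $\kappa=\min\{\frac14,(\e C_0A)^{-1}\}$, and let $K$ solve
\[
K'=1-\tfrac\kappa2\log K,\qquad K(0)=1 .
\]
Then $K$ is increasing and stays below $\e^{2/\kappa}$. Hence $\gamma=\kappa/K$ is nonincreasing and
\[
\tfrac14\ge\gamma\ge\kappa\e^{-2/\kappa}\ge\e^{-3/\kappa}\ge\e^{-C_*(1+A)}=\eta ,
\]
where $C_*=\max\{12,3\e C_0\}$. Differentiating the equation gives $(\log K')'=-\gamma/2$, and so
$K'=\e^{-\Gamma/2}$. With $\delta=\eta/2$, we have $\delta s-\Gamma(s)\le-\Gamma(s)/2$. Therefore
\[
1+\int_0^s\e^{\delta s'-\Gamma(s')}\dd s'\le K(s),\qquad\Theta\le\e\kappa,\qquad C_0A\Theta\le1 .
\]

Let $r\ge1$, and suppose that $g\le h$ on $(0,r/3]$. Lemma~\ref{lem:MS} with $\xi=a$, the inequality
$\mu[\e^U]\le\mu[\e^{2U}]^{1/2}$ and Proposition~\ref{prop:key} yield
\[
\log g(r)\le-2\Gamma(\log r)+1+\Gamma(\log r)=\log h(r).
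\]
As $g\le h$ on $(0,1)$, induction over the intervals $(0,3^n)$ shows that $g\le h$ everywhere. In
particular $g(r)\le\e\,r^{-\eta}$ for $r\ge1$. For $|x-y|\ge3$, the claim follows by taking
$X=\emptyset$ and $r=|x-y|/3$, since $\e\,3^{1/4}<4$. For $|x-y|<3$, it is trivial.
\end{proof}

\begin{rem}
Up to constants, the pair $K$ and $Y=K'$ solves $K'=Y$, $Y'=-Y/K$. This is the spin wave part of the
renormalization group flow of \cite{GDRT} at $\sigma=2$, with $K$ the stiffness and $Y$ the long-range
coupling at distance $\e^s$. The proof shows that this flow gives a rigorous upper bound on correlations.
\end{rem}

\begin{rem}
Theorem~\ref{thm:decay} extends to spins $S_u$ in the unit sphere of $\R^N$, $N\ge3$. Put
$z_u=S^1_u+\ii S_u^2$, and translate $\arg z_u$ while $|z_u|$ and the other components are kept fixed.
Only the couplings of the first two components are modified. The argument then applies unchanged, with
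$\operatorname{Re}z_u\bar z_v$ in place of $\cos\nabla_{uv}\theta$ and $z_x\bar z_y$ in place of
$\e^{\ii(\theta_x-\theta_y)}$. Averaging over the coordinate planes gives
$|\mu[S_x\cdot S_y]|\le2N|x-y|^{-\eta}$.
\end{rem}

\section{Stability of the Nearest Neighbour Phase}\label{sec:stable}

If we used $\xi=a$ for the nearest neighbour couplings, we would obtain Theorem~\ref{thm:stable} with
$\beta$ in place of $\Upsilon(\beta)$. To reach the helicity modulus, we add a corrector in each block,
as is customary in homogenization. Throughout this section, $\beta>0$ is fixed, and $H_B''$ is the Hessian
of $H_B$. Thus $\zeta\cdot H_B''\zeta=\beta\sum_{e\in E_B}(\nabla_e\zeta)^2\cos\nabla_e\theta$.

\begin{lem}\label{lem:corrector}
There are smooth functions $\chi_p:\T^B\to\R^B$, linear in $p\in\R^2$ and with vanishing components
outside $B^\circ$, such that
\[
W_B(p)=(\lambda_p+\chi_p)\cdot H_B''(\lambda_p+\chi_p)+\tr\big((D\chi_p)^2\big)
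\]
satisfies $\langle W_B(p)\rangle_B=\Phi_B(p)$ for all boundary spins. Here $D\chi_p$ is the
$B^\circ\times B^\circ$ matrix of derivatives.
\end{lem}

\begin{proof}
We drop the indices $B$ and $p$. Let $j=\lambda\cdot\nabla H$, where $\nabla H$ is the gradient in all
spins of $B$. Then \eqref{eq:Phi} reads $\Phi=\langle\lambda\cdot H''\lambda\rangle-\Var(j)$. The function
$(j-\langle j\rangle)\e^{-H}$ has integral zero over $\T^{B^\circ}$. Using the gradient and the Laplacian
of that torus, we can thus define
\[
\chi=\e^{H}\nabla\Delta^{-1}\big((j-\langle j\rangle)\e^{-H}\big).
\]
It satisfies $L:=\dv\chi-\chi\cdot\nabla H=j-\langle j\rangle$. Integration by parts gives
$\langle\chi\cdot\nabla f\rangle=-\langle Lf\rangle$ for smooth $f$. With $f=j$, we obtain
$\langle\chi\cdot H''\lambda\rangle=-\Var(j)$. With $f=L$, we obtain
\[
\Var(j)=-\langle\chi\cdot\nabla L\rangle
=\big\langle\chi\cdot H''\chi+(D\chi\,\chi)\cdot\nabla H-\chi\cdot\nabla\dv\chi\big\rangle
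=\big\langle\chi\cdot H''\chi+\tr((D\chi)^2)\big\rangle .
\]
The last step uses $\langle(D\chi\,\chi)\cdot\nabla H\rangle=\langle\dv(D\chi\,\chi)\rangle$ and
$\dv(D\chi\,\chi)=\chi\cdot\nabla\dv\chi+\tr((D\chi)^2)$. Altogether,
$\langle W\rangle=\langle\lambda\cdot H''\lambda\rangle-2\Var(j)+\Var(j)=\Phi$.
\end{proof}

From now on, a \emph{block} is any translate of $\{0,\dots,\ell\}^2$ by a vector in $\ell\Z^2$, and we
translate the above objects accordingly. The sets $E_B$ partition the edges of $\Z^2$. For a square $Q$
made of $n\times n$ blocks, let $\langle\cdot\rangle_Q$ be the nearest neighbour Gibbs expectation over
the interior of $Q$, given the other spins.

\begin{lem}\label{lem:LLN}
For $\ell\ge2$ and $\zeta>0$, there is $n$ such that, for all $p$ and all boundary spins,
\[
\sum_{B\subset Q}\langle W_B(p)\rangle_Q\le(\Upsilon_\ell+\zeta)\,n^2\ell^2|p|^2 .
\]
\end{lem}

\begin{proof}
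Otherwise the inequality fails along a sequence $n\to\infty$, for suitable boundary conditions and unit
vectors $p_n\to p$. Average the corresponding measures over the $n^2$ translations that move a block of
$Q$ to the origin, and take a weak limit point $\nu'$. This is an $\ell\Z^2$-invariant nearest neighbour
Gibbs state with $\nu'[W_B(p)]\ge(\Upsilon_\ell+\zeta)\ell^2$. By (N2), the average of its $\ell^2$
translates is $\nu$, and extremality forces $\nu'=\nu$. But
$\nu[W_B(p)]=\nu[\Phi_B(p)]=\Upsilon_\ell\ell^2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:stable}}]
Let $\delta=2-\sigma$, $\gamma\equiv\eta$ and $A\le1$. Choose $\ell$ and $\zeta>0$ such that
\[
\tau:=1-2\pi(\Upsilon_\ell+\zeta)\eta>0,
\]
and take $n$ from Lemma~\ref{lem:LLN}. In this proof, $C$ and the constants in $O(\cdot)$ may depend on
$\beta,\eta,\ell,n$. They do not depend on $A$, $M$, $r$, or the admissible tuple at scale $r$, which we
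now fix.

Call a block \emph{good} if its convex hull lies in the annulus $\{1\le|w-x|\le r\}$ or in the same
annulus around $y$. On such a block, $a$ is the restriction of $\eta\log(r/|w-x|)$ or of
$-\eta\log(r/|w-y|)$. Let $p_B$ be the gradient of this function at the lower left corner of $B$, and let
$t_B$ be the distance of that corner from the centre of the annulus. Then $|p_B|=\eta/t_B$, and
\begin{equation}\label{eq:pB}
\nabla_ea=\nabla_e\lambda_{p_B}+O(t_B^{-2})\quad(e\in E_B),\qquad
\sum_{B\text{ good}}\ell^2|p_B|^2=4\pi\eta^2\log r+O(1).
\end{equation}
We apply Lemma~\ref{lem:MS} with $\xi=a+\chi_{p_B}$ on the interior of each good block, and $\xi=a$
elsewhere. In particular $\xi_x-\xi_y=2\eta\log r$. Furthermore, $\xi_u=0$ if $a_u=0$, and always
$|\xi_u-a_u|\le C/d_{X'}(u)$.

\emph{Step 1: nearest neighbour couplings and determinant.}
Rows of $D\xi$ vanish outside the interiors of good blocks, so
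$\det(1+\ii D\xi)=\prod_{B\text{ good}}\det(1+\ii D\chi_{p_B})$. For a real matrix $P$, we have
$|\det(1+\ii P)|^2=\det(1+P^2)$. Since $D\chi_{p_B}=O(t_B^{-1})$, Taylor expansion and \eqref{eq:pB} show
that for good $B$
\[
\beta\sum_{e\in E_B}(\cosh\nabla_e\xi-1)\cos\nabla_e\theta+\log|\det(1+\ii D\chi_{p_B})|
\le\tfrac12W_B(p_B)+Ct_B^{-3}.
\]
The errors sum to $O(1)$. Among the other blocks on which $a$ does not vanish, $O(1)$ are adjacent to $x$
or $y$, and $O(r)$ meet one of the circles of radius $r$, where $\nabla_ea=O(1/r)$. They contribute $O(1)$
in total. Thus the nearest neighbour terms and the logarithm of the determinant add up to at most
$V+C$, where
\[
V=\tfrac12\sum_{B\text{ good}}W_B(p_B).
\]

\emph{Step 2: the couplings $I$.}
Consider a relevant pair. If $a_v\ne0$, then $d_{X'}(v)\ge t$. Hence
$|\nabla_{uv}\xi-\nabla_{uv}a|\le C/t$ in any case. The addition formula for $\cosh$ and
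Lemma~\ref{lem:closure} give
\begin{align*}
|I_{uv}|\,|\cosh\nabla_{uv}\xi-\cosh\nabla_{uv}a|
&\le C|I_{uv}|\e^{|\nabla_{uv}a|}\big(t^{-1}|\nabla_{uv}a|+t^{-2}\big)\\
&\le CA\rho^{-4+\delta}\omega_{X'}(u,v)\big(t^{-1}\log(1+\rho/t)+t^{-2}\big).
\end{align*}
For fixed $u$, the terms with $\rho\le t/2$ sum to at most $CAt^{-2}\sum_{z\ne0}|z|^{-3+\delta}$. By
Lemma~\ref{lem:sum}, the others sum to at most $CAt^{-3+\delta}$. After summation over $u$, we see that the
couplings $I$ contribute at most $U+CA(1+\log r)$ to the exponent in Lemma~\ref{lem:MS}, with $U$ as in
\eqref{eq:U}. The Cauchy--Schwarz inequality now yields
\begin{equation}\label{eq:split}
\log|G_\mu(x,y)|\le-2\eta\log r+C+CA\log r+\tfrac12\log\mu[\e^{2V}]+\tfrac12\log\mu[\e^{2U}].
\end{equation}

\emph{Step 3: the term containing $V$.}
By \eqref{eq:Jensen}, $\frac12\log\mu[\e^{2V}]\le\tilde\mu[V]$, where
$\tilde\mu=\e^{2V}\mu/\mu[\e^{2V}]$. Tile the plane by squares $Q$ of $n\times n$ blocks. As in Step~1,
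the squares that contain a block which is not good contribute $O(1)$ to $V$ and to the sum in
\eqref{eq:pB}.

Let $Q$ consist of good blocks, and let $p_Q$ and $t_Q$ be the values of $p_B$ and $t_B$ for one of them.
Then $p_B=p_Q+O(t_Q^{-2})$ for all $B\subset Q$. Condition $\tilde\mu$ on the spins outside the interior of
$Q$. By \eqref{eq:summable}, the resulting law has density $\exp(O(A+t_Q^{-2}))$ with respect to
$\langle\cdot\rangle_Q$. Since $W_B(p_B)=O(t_Q^{-2})$, Lemma~\ref{lem:LLN} implies
\[
\tilde\mu\Big[\sum_{B\subset Q}W_B(p_B)\Big]
\le(\Upsilon_\ell+\zeta+CA)\sum_{B\subset Q}\ell^2|p_B|^2+Ct_Q^{-3}.
\]
We sum over $Q$ and use \eqref{eq:pB} to obtain
\[
\tfrac12\log\mu[\e^{2V}]\le2\pi(\Upsilon_\ell+\zeta)\eta^2\log r+CA\log r+C
=(1-\tau)\eta\log r+CA\log r+C .
\]

\emph{Step 4: the induction.}
Here $h(s)=Ms^{-\eta}$ for $s\ge1$, and $\Theta\le M\eta\big(1+\frac1{\eta-\delta}\big)$. If $g\le h$ on
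$(0,r/3]$, then \eqref{eq:split}, Step~3 and Proposition~\ref{prop:key} give
\[
\log g(r)\le-(1+\tau)\eta\log r+C_1+C_1A\log r+C_0A\Theta(1+\eta\log r),
\]
with $C_1>0$ independent of $A$, $M$ and $r$. Set $M=\e^{C_1+1}$. Then choose $A$ so small that
$C_0A\Theta\le\min\{1,\tau/2\}$ and $C_1A\le\tau\eta/2$. It follows that $g(r)\le h(r)$, and by induction
$g\le h$ everywhere. Taking $X=\emptyset$ and $r=|x-y|/3$ completes the proof.
\end{proof}

\section{Long Range Order}\label{sec:order}

The remaining statements follow from the infrared bound, which we recall in the form we need. It applies
because $|z|^{-2-\sigma}$ is a positive superposition of the massive free covariances $K_0(m|z|)$, and is
therefore reflection positive.

\begin{prop}[\cite{FSS,FILS}]\label{prop:IR}
Let $J$ be given by \eqref{eq:pert} with $\beta\ge0$ and $\eps,\sigma>0$, and put
$\mathcal E(k)=\sum_{z\neq 0}J_{0z}(1-\cos k\cdot z)$. Let $\mu$ be a weak limit point of the Gibbs
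measures with periodized couplings on tori of even side length. Then $\mu$ is a translation invariant Gibbs
state, and
\[
G_\mu(0,x)=m_*+\int_{[-\pi,\pi]^2}\e^{\ii k\cdot x}\,\widehat G(k)\,\frac{\mathrm dk}{(2\pi)^2},
\qquad m_*\ge0,\qquad0\le\widehat G(k)\le\frac2{\mathcal E(k)} .
\]
\end{prop}

By the Riemann--Lebesgue lemma, the model is ordered if $m_*>0$. Let $\delta=2-\sigma\in(0,2)$. Keeping
only the terms with $|z|\le\max\{1,1/|k|\}$ in $\mathcal E$, we find a universal $c>0$ such that
\begin{equation}\label{eq:E}
\mathcal E(k)\ge c\eps|k|^2\Big(1+\int_0^{\log_+(1/|k|)}\e^{\delta s}\dd s\Big)
\ge\tfrac c2\,\eps|k|^{\sigma},\qquad k\in[-\pi,\pi]^2 .
\end{equation}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:order}}]
Let $\mu$ be as in Proposition~\ref{prop:IR}, and suppose that $m_*=0$. For
$\Lambda=\{1,\dots,R\}^2$, the bound \eqref{eq:E} gives
\[
\frac1{R^4}\sum_{x,y\in\Lambda}G_\mu(x,y)
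\le\frac C\eps\int_{\R^2}|k|^{-\sigma}\prod_{i=1,2}\min\{1,(Rk_i)^{-2}\}\dd k
=\frac{C'}{\eps}R^{-(2-\sigma)} .
\]
On the other hand, $G_\mu(x,y)\ge G^0_\beta(x-y)$ by Ginibre's inequality, so the left side is at least
$c'R^{-\eta}$. As $\eta<2-\sigma$, this is a contradiction for large $R$.
\end{proof}

We finally put the pieces together.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
The couplings \eqref{eq:pure} dominate $\beta\mathbf 1_{u\sim v}$. By Ginibre's inequality and (N1),
$G^{\mathrm f}(x)\ge c|x|^{-1}$ for all $\beta\ge\bkt$. Theorem~\ref{thm:decay} with $A=\beta$ provides the
algebraic upper bound as soon as
\[
\delta=2-\sigma\le\tfrac12\e^{-C_*(1+\beta)} .
\]
For $\sigma=2$, this is always true. For small $\delta>0$, it is true when
$\beta\le(2C_*)^{-1}\log(1/\delta)$. This proves (i) and the last assertion.

For (ii), note that \eqref{eq:pure} is the case of \eqref{eq:pert} with nearest neighbour coupling $0$ and
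$\eps=\beta$. We evaluate Proposition~\ref{prop:IR} at $x=0$, use \eqref{eq:E}, and substitute
$s=\log(1/|k|)$. For $0<\delta\le\frac12$, we obtain
\[
1-m_*\le\frac C\beta\Big(1+\int_0^\infty\frac{\mathrm ds}{1+(\e^{\delta s}-1)/\delta}\Big)
=\frac C\beta\Big(1+\frac{\log(1/\delta)}{1-\delta}\Big).
\]
Hence $m_*>0$ once $\beta$ exceeds a sufficiently large multiple of $\log(1/\delta)$.
\end{proof}

\appendix
\section{A Lattice Sum}\label{app}

The following estimate was used for the distant pairs in Proposition~\ref{prop:key} and in
Section~\ref{sec:stable}. It says that the neighbourhoods of earlier centres are too small to matter.

\begin{lem}\label{lem:sum}
Let $t\ge1$ and $0\le\delta\le\frac14$. Let $X\subset\Z^2$ be finite and $t$-separated, and let
$d_X(u)=t$. Then, with a universal constant $C$,
\[
\sum_{v:\,|u-v|>t/2}|u-v|^{-4+\delta}\,\omega_X(u,v)\Big(1+\frac t{d_X(v)}\Big)^{1/2}
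\log^2\Big(2+\frac{|u-v|}t\Big)\le Ct^{-2+\delta}.
\]
\end{lem}

\begin{proof}
Let $R=2^jt$ with $j\ge0$. We first claim that
\begin{equation}\label{eq:avg}
\sum_{v:\,|u-v|\le R}\Big(1+\frac t{d_X(v)}\Big)\le CR^2 .
\end{equation}
The terms with $d_X(v)\ge t$ are at most $2$. Every other $v$ lies within distance $t$ of a point of $X$
that is within distance $2R$ of $u$. By separation, there are at most $C(R/t)^2$ such points. Each of them
accounts for at most $2t\sum_{|w|<t}\langle w\rangle^{-1}\le Ct^2$, which proves \eqref{eq:avg}.

Now consider the shell $R/2<|u-v|\le R$. Since $1+R/d_X(v)\le(1+2^j)(1+t/d_X(v))$, we have on this shell
\[
\omega_X(u,v)\Big(1+\frac t{d_X(v)}\Big)^{1/2}\le(1+2^j)\Big(1+\frac t{d_X(v)}\Big).
\]
By \eqref{eq:avg}, the shell contributes at most
\[
CR^{-4+\delta}\,2^j(j+1)^2R^2=Ct^{-2+\delta}\,2^{-j(1-\delta)}(j+1)^2,
\]
and this is summable in $j$.
\end{proof}

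\end{document}
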